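# Large acyclic sets and sublinear colourings of oriented graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every oriented graph with $n$ vertices and average degree $d$ has an induced acyclic subgraph on $\Omega(n\log d/d)$ vertices. This proves the conjecture of Aharoni, Berger and Kfir up to a constant factor. Erdős and Neumann-Lara conjectured that oriented graphs of maximum degree $\Delta$ have dichromatic number $O(\Delta/\log\Delta)$, and previous general bounds were linear in $\Delta$. We prove the bound $O(\Delta\log\log\Delta/\log\Delta)$. We also prove the fractional version of their conjecture, and the conjecture itself for graphs with at most $\exp(\Delta^{1-\varepsilon})$ vertices.

## 1. Introduction

An *oriented graph* $D$ is an orientation of a finite simple graph. Degrees, neighbourhoods and distances refer to the underlying graph, and logarithms are natural. A vertex set is *acyclic* if it induces no directed cycle. The largest size of an acyclic set is $\vec\alpha(D)$. The *dichromatic number* $\vec\chi(D)$ is the least number of acyclic sets covering the vertices. Its fractional version $\vec\chi_f(D)$ is the least $k$ such that some random acyclic set contains each vertex with probability at least $1/k$.

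Lei, Wang and Wang [14], confirming conjectures of Aboulker, Havet, Pirot and Schabanel [1], determined the extremal orders of $\vec\alpha$ and $\vec\chi$ for triangle-free oriented graphs. In that setting the large acyclic sets are simply the independent sets of size $\Omega(n\log d/d)$ found by Ajtai, Komlós and Szemerédi [3]. Two older conjectures predict that this logarithmic gain holds in *every* oriented graph.

* **Erdős and Neumann-Lara (1979; see [8]).** If $D$ has maximum degree $\Delta$, then $\vec\chi(D)=O(\Delta/\log\Delta)$.
* **Aharoni, Berger and Kfir [2].** If $D$ has $n$ vertices and average outdegree $d^+$, then $\vec\alpha(D)\ge(1-o(1))\,n\log_2 d^+/d^+$.

The predicted order of $\vec\alpha$ is known for tournaments [9, 17] and for random oriented graphs [11, 16]. For bounded clique number it follows from OpenAI's recent proof of the Ajtai–Erdős–Komlós–Szemerédi conjecture; see [7] for an account and a fractional strengthening.

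For general oriented graphs, as far as we know, the greedy bounds had been improved only by constant factors. Harutyunyan and Mohar [12] obtained such an improvement for $\vec\chi$, and Golowich [10] proved $\vec\chi\le\frac25\Delta+O(1)$. Kawarabayashi and Picasarri-Arrieta [13] proved $\vec\chi\le\frac{\sqrt2}{2}\max_v\sqrt{d^+(v)d^-(v)}+2$. See [6, Section 3] for a recent summary.

**Theorem 1.** *Let $D$ be an oriented graph on $n$ vertices.*

*(a) If $D$ has average degree at most $d$, then it has at least $\exp\big((\frac1{10}-o(1))\,n\log^2 d/d\big)$ acyclic sets, and*
$$\vec\alpha(D)\ge\Big(\frac1{10}-o(1)\Big)\frac{n\log d}{d}.$$

*(b) If $D$ has maximum degree at most $\Delta$, then $\vec\chi_f(D)\le(40+o(1))\,\Delta/\log\Delta$.*

*The error terms tend to zero as $d\to\infty$ or $\Delta\to\infty$, uniformly in $D$.*

**Theorem 2.** *Let $D$ be an oriented graph on $n$ vertices with maximum degree at most $\Delta$, where $\Delta\ge3$.*

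*(a) For an absolute constant $C$,*
$$\vec\chi(D)\le C\,\frac{\Delta\log\log\Delta}{\log\Delta}.$$

*(b) If $0<\varepsilon<1$ and $n\le\exp(\Delta^{1-\varepsilon})$, then $\vec\chi(D)\le C_\varepsilon\,\Delta/\log\Delta$.*

**Corollary 3.** *Every oriented graph with $m\ge2$ arcs has dichromatic number $O(\sqrt m/\log m)$.*

To deduce the corollary, discard isolated vertices and split the others according to whether their degree exceeds $\sqrt m$. Each part has at most $2m$ vertices and induces maximum degree at most $2\sqrt m$, so Theorem 2(b) applies for large $m$.

There are tournaments on $k$ vertices with $\vec\alpha\le2\log_2k+1$ [9]. These and their disjoint unions show that the bounds on $\vec\alpha$, $\vec\chi_f$ and $\vec\chi$ in Theorem 1, Theorem 2(b) and Corollary 3 are best possible up to constant factors. We do not obtain the constant conjectured in [2]. For unrestricted $n$, Theorem 2(a) misses the Erdős–Neumann-Lara conjecture by a factor $\log\log\Delta$.

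Theorem 1 follows from an inequality with no degree hypothesis. Write $\lambda^S=\prod_{v\in S}\lambda_v$, and let $e(S)$ be the number of arcs inside $S$.

**Theorem 4.** *For every oriented graph with vertex set $V$ and every $\lambda\in[0,1]^V$,*
$$\sum_{S\text{ acyclic}}\lambda^S\ \ge\ \sum_{S\subseteq V}(\lambda/2)^S\,e^{-5e(S)}.$$

**Idea of the proof.** Start with a random set in which each arc incurs a finite penalty $\gamma$, and split it at random into an early half and a late half. Only half of the arcs between the two halves point backwards, so we can afford to penalise these by almost $2\gamma$. A variance identity shows that once their penalty exceeds the penalty within the halves, it can be raised to infinity almost for free. We then repeat inside each half. For Theorem 2(a), we carry out this procedure by a local random process, and use Brouwer's theorem to make it serve every vertex.

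## 2. Two lemmas

### Soft models

Let $X$ be a finite set of *sites*, with activities $\lambda_x\in(0,1]$ and symmetric penalties $\varphi(x,y)\in[0,\infty]$ for $x\ne y$. For $A\subseteq X$, let $\varphi(A)$ be the total penalty of the unordered pairs in $A$, and put
$$Z=\sum_{A\subseteq X}\lambda^Ae^{-\varphi(A)}.$$
The *Gibbs measure* gives $A$ probability $\lambda^Ae^{-\varphi(A)}/Z$. The *free energy* of an arbitrary random set $I\subseteq X$ is
$$F(I)=H(I)+\mathbb E\log\lambda^I-\mathbb E\varphi(I),$$
where $H$ is Shannon entropy. By Jensen's inequality, $F(I)\le\log Z$, with equality for the Gibbs measure.

Write $A+x$ and $A-x$ for insertion and deletion, and define
$$w_x(A)=\lambda_x\mathbf 1_{x\notin A}\exp\Big(-\sum_{y\in A}\varphi(x,y)\Big).$$
Inside expectations, $w_x$ means $w_x(I)$. Sums over $x\neq y$ are over ordered pairs. Comparing the weights of $A$ and $A+x$ shows that, under the Gibbs measure,
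$$\mathbb E\big[\mathbf 1_{x\in I}\,g(I-x)\big]=\mathbb E\big[w_x\,g(I)\big]\tag{1}$$
for every function $g$. This is the Georgii–Nguyen–Zessin identity. The variance computation in the next proof is known from spatial statistics [4] and from Bochner-type estimates of spectral gaps [5].

**Lemma 5.** *Let $I$ have the Gibbs distribution. Let $s\in\mathbb R^X$, and suppose that $\varphi$ is finite on pairs in the support of $s$. Then*
$$2\sum_xs_x^2\,\mathbb P(x\in I)+\sum_{x\ne y}s_xs_y\big(e^{\varphi(x,y)}-1\big)\mathbb P(x,y\in I)\ge0.$$

*Proof.* Put $Y_s(A)=\sum_xs_x(\mathbf 1_{x\in A}-w_x(A))$. For $x\notin A$,
$$Y_s(A+x)-Y_s(A)=s_x(1+w_x(A))+\sum_{y\ne x}s_yw_y(A)\big(1-e^{-\varphi(x,y)}\big).\tag{2}$$
Expand one factor of $Y_s(I)^2$ and apply (1). This gives
$$
\begin{aligned}
0\le\mathbb EY_s(I)^2&=\mathbb E\sum_xs_xw_x\big(Y_s(I+x)-Y_s(I)\big)\\
&=\mathbb E\sum_xs_x^2w_x(1+w_x)+\mathbb E\sum_{x\ne y}s_xs_yw_xw_y\big(1-e^{-\varphi(x,y)}\big).
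\end{aligned}
$$
Now $w_x\le1$ and $\mathbb Ew_x=\mathbb P(x\in I)$. Two applications of (1) give $\mathbb P(x,y\in I)=e^{-\varphi(x,y)}\mathbb E[w_xw_y]$. The lemma follows. ∎

### Labels

Let $D$ be an oriented graph on $V$. The *model of depth $j$* has sites $(v,\sigma)\in V\times\{0,1\}^j$. The labels $\sigma$ are ordered lexicographically. For an arc $v\to v'$, call the pair of sites $\{(v,\sigma),(v',\sigma')\}$

* *tied* if $\sigma=\sigma'$;
* *backward* if $\sigma>\sigma'$.

A backward pair is *new* if its labels differ only in the last bit, and *old* otherwise.

The model has parameters $(\lambda;\gamma,\beta,\Gamma)$. The site $(v,\sigma)$ has activity $2^{-j}\lambda_v$. Tied pairs have penalty $\gamma$, new backward pairs have penalty $\beta$, and old backward pairs have penalty $\Gamma$. All other pairs have penalty zero.

A set of sites with no tied or backward pair projects to an acyclic set of $D$. Indeed, if we choose one of its sites above each projected vertex, then the labels strictly increase along arcs.

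To *split* a set of sites, append an independent uniform bit to the label of each member.

**Lemma 6.** *Let $I$ be a random set in the model of depth $j-1$ with parameters $(\lambda;\gamma,\Gamma,\Gamma)$. Split it to obtain $I'$, considered in the model of depth $j$ with parameters $(\lambda;\gamma',\beta,\Gamma)$. If $\gamma'/2+\beta/4\le\gamma$, then $F(I')\ge F(I)$.*

*Proof.* Since $I'$ determines $I$, we have $H(I')=H(I)+\mathbb E|I|\log2$. This cancels the effect of halving the activities. Backward pairs become old backward pairs and keep their penalty. Pairs that are neither tied nor backward remain so. A tied pair stays tied with probability $1/2$. Because it carries only one arc, it becomes backward with probability $1/4$. Hence the expected penalty does not increase. ∎

## 3. Proofs of Theorems 4 and 1

In this section $\Gamma=\infty$. Write $Z_j(\lambda;\gamma,\beta)$ for the partition function at depth $j$.

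**Lemma 7.** *Let $j\ge1$, $\gamma\ge0$ and $\eta=2e^{-\gamma-2}$. If $e^\eta\lambda_v\le1$ for all $v$, then*
$$Z_j(\lambda;\gamma+1,\gamma+2)\le Z_j(e^\eta\lambda;\gamma,\infty).$$

*Proof.* For $\beta\ge\gamma+2$, set
$$\gamma(\beta)=\gamma+2e^{\gamma+1-\beta}\le\gamma+1,\qquad\lambda(\beta)=\exp(\eta-2e^{-\beta})\,\lambda.$$
Consider the Gibbs measure with parameters $(\lambda(\beta);\gamma(\beta),\beta,\infty)$. Let $W$ and $B$ be the expected numbers of tied pairs and new backward pairs.

For each $\rho\in\{0,1\}^{j-1}$, apply Lemma 5 with $s=1$ on sites labelled $\rho0$, with $s=-1$ on sites labelled $\rho1$, and with $s=0$ elsewhere. The support contains no old backward pair. Summing over $\rho$ gives
$$(e^\beta-1)B\le\mathbb E|I|+(e^{\gamma(\beta)}-1)W.$$
Thus $B\le2e^{-\beta}(\mathbb E|I|+e^{\gamma+1}W)$, and so
$$\frac{d}{d\beta}\log Z_j(\lambda(\beta);\gamma(\beta),\beta)=2e^{-\beta}\mathbb E|I|+2e^{\gamma+1-\beta}W-B\ge0.$$
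At $\beta=\gamma+2$, this partition function is at least $Z_j(\lambda;\gamma+1,\gamma+2)$. As $\beta\to\infty$, it tends to $Z_j(e^\eta\lambda;\gamma,\infty)$. ∎

*Proof of Theorem 4.* Discard the vertices with $\lambda_v=0$. Put $\gamma_j=4+(4/3)^j$. Then
$$\gamma_0=5,\qquad\frac{\gamma_j+1}{2}+\frac{\gamma_j+2}{4}=\gamma_{j-1}.$$
Since $\gamma_j\ge5+j/3$, we also have $\sum_{j\ge1}2e^{-\gamma_j-2}\le6e^{-7}<\log1.01$.

Lemma 6, applied to a Gibbs measure, gives $Z_{j-1}(\,\cdot\,;\gamma_{j-1},\infty)\le Z_j(\,\cdot\,;\gamma_j+1,\gamma_j+2)$. Alternating this with Lemma 7, we obtain, for every $j$,
$$\sum_{S\subseteq V}(\lambda/2)^Se^{-5e(S)}=Z_0(\lambda/2;5,\infty)\le Z_j(0.505\lambda;\gamma_j,\infty).$$

On the right, configurations containing a tied pair contribute at most $e^{-\gamma_j}\exp(\sum_v\lambda_v)$. This tends to zero as $j\to\infty$. Every other configuration of positive weight projects to an acyclic set. Those projecting to a given set $S$ have total weight at most
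$$\prod_{v\in S}\big(e^{0.505\lambda_v}-1\big)\le\lambda^S.$$
Letting $j\to\infty$ proves the theorem. ∎

*Proof of Theorem 1(a).* Let $N$ be the number of acyclic sets, and apply Theorem 4 with $\lambda\equiv1$. Bound the logarithm of its right side from below by the free energy of a binomial random set of density $p=\log d/(5d)$. This gives
$$\log N\ge np\log\frac1{2p}-\frac52p^2nd=\Big(\frac1{10}-o(1)\Big)\frac{n\log^2d}{d}.$$
For real $0<k\le n$, there are at most $(en/k)^k$ vertex sets of size at most $k$. If $k=cn\log d/d$ with $c>0$ fixed, the logarithm of this bound is $(c+o(1))n\log^2d/d$. Hence $\vec\alpha(D)>k$ whenever $c<1/10$ and $d$ is large. ∎

*Proof of Theorem 1(b).* By linear programming duality, it suffices to find, for any positive vertex weights $a_v$, an acyclic set carrying a fraction $(\frac1{40}-o(1))\log\Delta/\Delta$ of the total weight. Scale so that all $a_v\ge1$, and put $\ell_v=\lfloor\log_2a_v\rfloor$.

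Define an oriented graph $\widehat D$ on the pairs $(v,\omega)$ with $\omega\in\{0,1\}^{\ell_v}$. Put $(v,\omega)\to(v',\omega')$ when $v\to v'$ and one of the two strings is a prefix of the other. This graph has $\hat n=\sum_v2^{\ell_v}\ge\frac12\sum_va_v$ vertices. Its number of arcs is
$$\sum_{v\to v'}2^{\max(\ell_v,\ell_{v'})}\le\Delta\hat n.$$
By part (a), it has an acyclic set $\widehat S$ of size at least $(\frac1{20}-o(1))\hat n\log\Delta/\Delta$.

Choose a uniformly random infinite binary string. Its prefixes select a copy of $D$ in $\widehat D$, and this copy meets $\widehat S$ in an acyclic set $S$. The vertex $(v,\omega)$ is selected with probability $2^{-\ell_v}$. Therefore $\mathbb E\sum_{v\in S}a_v\ge|\widehat S|$, as required. ∎

## 4. A local version of the interpolation

A Gibbs measure can have long-range dependence, which prevents a direct use of the local lemma. We replace it by a process that runs for a time independent of the number of vertices.

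Let $\Lambda$ be sufficiently large, and put $L=\log\Lambda$. In this section $D$ is an oriented graph with vertex weights $u_v\ge0$, of total $U$, satisfying
$$u_v\le\Lambda^{-2},\qquad\sum_{v'\in N[v]}u_{v'}\le\Lambda^4,\qquad\sum_{v\to v'}u_vu_{v'}\le\frac{UL}{1000\log L}.\tag{3}$$
Here $N[v]$ is the closed neighbourhood, and the first two conditions hold for every $v$.

### 4.1 The process

Now put $\gamma_j=100(1.1)^j\log L$. Let $J$ be least with $\gamma_J\ge2L$, and let $\Gamma=2\gamma_J$. Then $\Gamma\le5L$ and $J\Gamma\le L^2$.

The process has $J$ stages, each of a duration $\tau$ chosen later. At time $t$ in stage $j$, we use the model of depth $j$ with parameters
$$\big(e^{t/(J\tau)-1}\Lambda u;\ \gamma_j,\ \beta(t),\ \Gamma\big),$$
where $\beta(t)$ increases linearly during the stage from $1.8\gamma_{j-1}$ to $\Gamma$. In particular, the current penalties $\gamma=\gamma_j$ and $\beta=\beta(t)$ satisfy
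$$\gamma\ge100\log L,\qquad1.6\gamma\le\beta\le5L.\tag{4}$$

Initially, each vertex $v$ independently holds a particle with probability $u_v$. Further particles are *proposed* at $v$ by an independent Poisson process of rate $\Lambda u_v$. Every particle has an exponential lifetime of mean one and a uniform infinite binary string, all independent. In stage $j$, its label consists of the first $j$ bits of its string.

Let $I$ be the current set of occupied sites. A proposal at site $x$ at time $t$ is accepted with probability
$$e^{t/(J\tau)-1}\,\mathbf 1_{x\notin I}\exp\Big(-\sum_{y\in I}\varphi(x,y)\Big),$$
using an independent uniform variable attached to the proposal.

Thus $I$ is split at the start of each stage. Within a stage, it is a Markov chain in which $x$ is inserted at rate $w_x(I)$ and deleted at rate one. Vertices of weight zero never hold particles, and we ignore them in this section.

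The *output* $S$ is the set of vertices that, at time $J\tau$, hold a particle belonging to no tied or backward pair of $I$. It is acyclic.

**Proposition 8.** *There is an absolute constant $C_1\ge1$ such that, with $\tau=\Lambda^{C_1}$, the output satisfies $\mathbb E|S|\ge0.8U$.*

### 4.2 Approximate equilibrium

Fix a time in the interior of a stage. Every configuration then has positive probability. For $x\notin A$, put
$$P^+_{x,A}=\mathbb P(I=A+x),\qquad P^-_{x,A}=\mathbb P(I=A)\,w_x(A).$$
The *entropy production* is
$$\mathcal E=\sum_{x,\ A\not\ni x}(P^+_{x,A}-P^-_{x,A})\log\frac{P^+_{x,A}}{P^-_{x,A}}\ \ge\ \sum_{x,\ A\not\ni x}\frac{(P^+_{x,A}-P^-_{x,A})^2}{P^+_{x,A}+P^-_{x,A}}.\tag{5}$$
The net probability flow from $A$ to $A+x$ is $P^-_{x,A}-P^+_{x,A}$. Differentiating the free energy, including its changing parameters, therefore gives
$$\frac{dF}{dt}=\mathcal E+\frac{\mathbb E|I|}{J\tau}-\beta'(t)B,\tag{6}$$
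where $B$ is again the expected number of new backward pairs.

We write $\approx$ and $\lesssim$ for equality and inequality up to an **additive** error of at most $\Lambda^{O(1)}\sqrt{U\mathcal E}$. All implicit exponents are absolute. In particular, they do not depend on $\tau$.

Write $x\sim y$ if the sites $x,y$ lie over adjacent vertices, and let
$$n_x(A)=1+\#\{z\in A:x\sim z\}+\#\{(z,y)\in A^2:x\sim z\sim y\}.$$
We claim that
$$\mathbb E\sum_x(\mathbf 1_{x\in I}+w_x)\,n_x(I)^4\le\Lambda^{O(1)}U.\tag{7}$$

To see this, let $\xi_v$ count the initial and proposed particles at $v$ whose lifetimes have not expired, whether or not they were accepted. The $\xi_v$ are independent and bound the numbers of particles present. Each is dominated by the sum of a Bernoulli variable of mean $u_v$ and a Poisson variable of mean $\Lambda u_v\le1$. Hence $\mathbb E\xi_v^k=O(\Lambda u_v)$ for $1\le k\le9$. Also, the sum of $w_x$ over the sites above $v$ is at most $\Lambda u_v$. Expanding the fourth power bounds the left side of (7) by a constant times
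$$\sum_Q\prod_{v\in Q}\Lambda u_v,$$
where $Q$ ranges over nonempty connected vertex sets of size at most nine. By (3), this is $O(\Lambda^{41}U)$, proving (7).

By (5), (7) and Cauchy–Schwarz, every function satisfying $|g(x,A)|\le\Lambda^{O(1)}n_x(A)^2$ obeys an approximate form of (1):
$$\mathbb E\sum_{x\in I}g(x,I-x)\approx\mathbb E\sum_xw_x\,g(x,I).\tag{8}$$

We record two consequences. Let $k_{zx}$ and $k_{zxy}$ be deterministic coefficients of absolute value at most $\Lambda^{O(1)}$. Suppose that $k_{zx}=0$ unless $x\sim z$, and that $k_{zxy}=0$ unless $x\sim z\sim y$. Then
$$\mathbb E\sum_{z\in I}\sum_xk_{zx}w_x\approx\mathbb E\sum_{z\in I}\sum_{x\in I}k_{zx},\tag{9}$$
$$\mathbb E\sum_{z\in I}\sum_{x\ne y}k_{zxy}w_xw_y\approx\mathbb E\sum_{z\in I}\ \sum_{\substack{x,y\in I\\x\ne y}}k_{zxy}e^{\varphi(x,y)}.\tag{10}$$
The first is immediate from (8). For the second, use $w_y(A)=e^{\varphi(x,y)}w_y(A+x)$ for $x\notin A$ and $y\ne x$. Then apply (8) first in $x$ and next in $y$. Both test functions are admissible, because $e^{\varphi(x,y)}\le\Lambda^5$ and $\sum_{y\sim z}w_y\le\Lambda^5$.

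### 4.3 Backward pairs are rare

**Lemma 9.** *Put $\mu=\mathbb E|I|+U$. There is an absolute constant $C_0\ge0$ such that, at every time in the interior of a stage,*
$$B\le L^{-2}\mu+\Lambda^{C_0}\sqrt{U\mathcal E}.$$

*Proof.* Let $C_x$ be the set of sites forming a new backward pair with $x$, and let $T_x$ be the set of sites tied with $x$. All sites of $T_x$ have the label of $x$. All sites of $C_x$ have that label with its last bit changed. Put $c_x=|I\cap C_x|$ and $d_x=|I\cap T_x|$.

Let $\Theta$ be the expected number of triples in $I$ that consist of two new backward pairs and one tied pair. We first bound $\Theta$ by applying the variance identity inside neighbourhoods. We then use a local counting argument in the spirit of Shearer [15].

**Step 1: few triangles.** We have $w_x\le\lambda_xe^{-\gamma d_x}$ and $\sum_x\lambda_x\le\Lambda U$. Also $k^2e^{-\gamma k}\le\Lambda^{-1}$ for $k>L$. Applying (8) to $d_x^2\mathbf 1_{d_x>L}$ gives
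$$\mathbb E\sum_{x\in I}d_x^2\lesssim L^2\mathbb E|I|+U\le L^2\mu.\tag{11}$$

Set $\theta=L^5e^\gamma/(e^\beta-1)$. By (4),
$$\theta^2e^\gamma\le4L^{10}e^{3\gamma-2\beta}\le4L^{10}e^{-\gamma/5}\le4L^{-10}.\tag{12}$$
For each site $z$, let $s^z$ equal $1$ on $C_z$, equal $-\theta$ on $T_z$, and vanish elsewhere. Let $Y_z=Y_{s^z}$ be the function from the proof of Lemma 5.

Apply (8) to $g(x,A)=\sum_{z\in A}s_x^zY_z(A+x)$, which has absolute value at most $\Lambda^{O(1)}n_x(A)$. We obtain
$$0\le\mathbb E\sum_{z\in I}Y_z(I)^2\approx\mathbb E\sum_{z\in I}\sum_xs_x^zw_x\big(Y_z(I+x)-Y_z(I)\big).$$
By (2), (9), (10) and $w_x\le1$, it follows that
$$0\lesssim\mathbb E\sum_{z\in I}\Big[2c_z+2\theta^2d_z+\sum_{\substack{x,y\in I\\x\ne y}}s_x^zs_y^z\big(e^{\varphi(x,y)}-1\big)\Big].$$
The contributions to the right side are as follows.

* The terms $2c_z$ contribute $4B$.
* Pairs within $C_z$ contribute $2(e^\gamma-1)\Theta$.
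* Pairs between $C_z$ and $T_z$ contribute $-4\theta(e^\beta-1)\Theta=-4L^5e^\gamma\Theta$. Here each triple has two choices of $z$ and two orders for the remaining pair.
* Pairs within $T_z$, together with the terms $2\theta^2d_z$, contribute at most $\theta^2e^\gamma\,\mathbb E\sum_{z\in I}d_z^2$.

Using (11) and (12), we get $2L^5e^\gamma\Theta\lesssim4B+4L^{-8}\mu$. Thus
$$L^4e^\gamma\Theta\lesssim2B/L+2L^{-9}\mu.\tag{13}$$

**Step 2: sparse parts of neighbourhoods have little weight.** Given a configuration $A$, call $Q\subseteq C_x$ *sparse* if
$$\sum_{z\in Q\cap T_y}w_z(A)\le L^{-4}\quad\text{for every }y\in Q.$$
Let $m_x(A)$ be the maximum of $\sum_{y\in Q}w_y(A)$ over sparse sets $Q$, and fix a maximiser $Q_x(A)$.

Suppose that we insert a site $y\in Q_x(A)\setminus A$. All weights can only decrease, so $Q_x(A)$ remains sparse. Its sites have a common label, so only $y$ and the sites tied with $y$ lose weight. Since $w_y\le\Lambda^{-1}\le L^{-4}$,
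$$m_x(A+y)\ge m_x(A)-2L^{-4}.\tag{14}$$

Put $K=\lceil L/\log L\rceil$, so that $2K\le L$. For $0\le k\le K$, say that $x\in A$ has *property $k$ in $A$* if
$$k\le|A\cap C_x|\le K+k\quad\text{and}\quad m_x(A)\ge2L^{-3}-2kL^{-4}.$$
The second condition implies $m_x(A)\ge L^{-3}$. Let $N_k$ be the expected number of sites with property $k$ in $I$.

For $k<K$, let $g(y,A)$ count the sites $x$ with property $k$ in $A$ for which $y\in Q_x(A)$. Then $g(y,A)\le n_y(A)$ and
$$\mathbb E\sum_yw_y\,g(y,I)\ge L^{-3}N_k.$$
By (14), every site counted by $g(y,I-y)$ has property $k+1$ in $I$. It is counted for at most $2K$ choices of $y\in I$. So (8) gives $L^{-3}N_k\lesssim2KN_{k+1}$, with an error bound uniform in $k$. Since $(2KL^3)^K\le L^{4K}\le\Lambda^5$, iteration yields
$$N_0\lesssim\Lambda^5N_K.$$
The accumulated error is still at most $\Lambda^{O(1)}\sqrt{U\mathcal E}$.

Another application of (8), together with (4), gives
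$$N_K\le\mathbb E\#\{x\in I:c_x\ge K\}\lesssim\Lambda Ue^{-\beta K}\le\Lambda^{-99}U.$$
A site $x\in I$ with $m_x(I)\ge2L^{-3}$ either has property $0$ or has $c_x>K$. Also $m_x(I)\le\Lambda^5$ always. Consequently,
$$\mathbb E\sum_{x\in I}m_x(I)\lesssim2L^{-3}\mathbb E|I|+2\Lambda^{-89}U\le2L^{-3}\mu.\tag{15}$$

**Step 3: conclusion.** The sites $y\in C_x$ with $\sum_{z\in C_x\cap T_y}w_z\le L^{-4}$ form a sparse set. Hence
$$\sum_{y\in C_x}w_y\le m_x(I)+L^4\sum_{y\in C_x}\ \sum_{z\in C_x\cap T_y}w_yw_z.$$
Sum over $x\in I$ and take expectations. By (9), (10) and (15),
$$2B\lesssim2L^{-3}\mu+2L^4e^\gamma\Theta.$$
Substituting (13) and absorbing the multiple of $B/L$ gives $B\lesssim L^{-2}\mu$. ∎

*Proof of Proposition 8.* Take $C_1=2C_0+1$. Before the first split, evaluate the initial set in the model of depth zero with activities $\Lambda u/e$ and penalty $\gamma_0$. By (3), its free energy is at least
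$$U(L-1)-\gamma_0\sum_{v\to v'}u_vu_{v'}\ge(0.9L-1)U.$$
Since $\gamma_j/2+1.8\gamma_{j-1}/4=\gamma_{j-1}$, Lemma 6 shows that no split decreases $F$.

Within a stage, $0\le\beta'\le\Gamma/\tau$ and $\Gamma L^{-2}\le1/J$. Thus (6) and Lemma 9 give
$$\frac{dF}{dt}\ge\mathcal E-\frac U{J\tau}-\frac{\Gamma\Lambda^{C_0}}{\tau}\sqrt{U\mathcal E}\ \ge\ -\frac U{J\tau}-\frac{\Gamma^2\Lambda^{2C_0}U}{4\tau^2}.$$
The total loss is at most $U+J\Gamma^2U/(4\Lambda)\le2U$. At the final time, therefore, $F\ge(0.9L-3)U$.

At that time every tied or backward pair has penalty at least $2L$. If $V(I)$ denotes the set of occupied vertices, then $\varphi(I)+L|S|\ge L|V(I)|$. By Jensen's inequality,
$$F-L\,\mathbb E|S|\le\log\sum_A\lambda^A\Lambda^{-|V(A)|}\le\sum_v\frac{e^{\Lambda u_v}-1}{\Lambda}\le2U.$$
Hence $\mathbb E|S|\ge(0.9-5/L)U\ge0.8U$. ∎

## 5. A guarantee at every vertex

Proposition 8 controls only the total size of the output. However, the law of the output depends continuously on the weights. We use this to obtain a bound at each vertex.

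**Proposition 10.** *There is an absolute constant $c>0$ such that the following holds for large $\Delta$. Every oriented graph of maximum degree at most $\Delta$ has a random acyclic set $S$, determined by independent random variables indexed by the vertices, such that for each vertex $v$:*

1. $\displaystyle\mathbb P(v\in S)\ge\frac{c\log\Delta}{\Delta\log\log\Delta}$;
2. *the event $v\in S$ depends only on variables within distance $\sqrt\Delta$ of $v$.*

*Proof.* Let $D$ be the graph, with vertex set $V$ of size $n$. Define $\Lambda$ by $\Lambda^{C_1+7}=\sqrt\Delta$, and put
$$L=\log\Lambda,\qquad p=\frac{L}{1000\Delta\log L},\qquad r=\lfloor3\log_2\Lambda\rfloor.$$
Fix an integer $M$ with $2^M>10n/p$.

**The auxiliary graph.** Let $\widehat D$ have vertices $(v,\omega)$, where $\omega$ is a binary string of length at most $M$. Put $(v,\omega)\to(v',\omega')$ if $v\to v'$, one string is a prefix of the other, and their lengths differ by at most $r$.

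For $\ell\in[0,M]^V$, define
$$z_{v,i}=\max\{0,1-|\ell_v-i|\},\qquad a_v=\sum_{i=0}^M2^iz_{v,i},\qquad u_{(v,\omega)}=p\,z_{v,|\omega|}.$$
Then $\sum_iz_{v,i}=1$ and $U=p\sum_va_v$. For each $v$, the nonzero $z_{v,i}$ occupy at most two consecutive levels, so
$$\sum_{i:\,z_{v,i}>0}2^i\le3a_v.\tag{16}$$

These weights satisfy (3). Each is at most $p\le\Lambda^{-2}$. Each closed neighbourhood has weight at most $p+p\Delta2^r\le\Lambda^4$. The sum over arcs is at most
$$p^2\sum_{v\to v'}\sum_{i,i'}z_{v,i}z_{v',i'}(2^i+2^{i'})=p^2\sum_{v\to v'}(a_v+a_{v'})\le p\Delta U.$$

Run the process on $\widehat D$, with output $\widehat S$. Write $v_i=(v,0^i)$. The automorphisms of the rooted binary tree preserve the weighted graph and act transitively on strings of each length. Proposition 8 therefore gives
$$\sum_{v,i}2^i\,\mathbb P(v_i\in\widehat S)=\mathbb E|\widehat S|\ge0.8U.\tag{17}$$

**Bounding the range.** Put $k=\lfloor\sqrt\Delta\rfloor-1$. Call a vertex $y$ of $\widehat D$ *unsafe* if there are $k$ proposals, at strictly decreasing times, at vertices $y_1,\dots,y_k$ with $y_1\in N[y]$ and $y_{i+1}\in N[y_i]$. Otherwise call it *safe*. Proposals in a closed neighbourhood have total rate at most $\Lambda^5$. Hence
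$$\mathbb P(y\text{ is unsafe})\le\frac{(\Lambda^5J\tau)^k}{k!}\le e^{-k}.$$

Let $\widehat S'$ consist of the safe vertices of $\widehat S$. Whether a proposal is accepted depends only on its own variables and on earlier particles at equal or adjacent vertices. Following these dependencies backwards shows that the event $y\in\widehat S'$ is determined by the variables within distance $k$ of $y$. By (16), replacing $\widehat S$ by $\widehat S'$ reduces the left side of (17) by at most $3e^{-k}U/p\le0.1U$.

**Returning to $D$.** Say that $v_i\in\widehat S'$ *survives* if there is no $v'_{i'}\in\widehat S'$ with $v'$ adjacent to $v$ and $i'>i+r$. Let $S$ be the set of vertices with a surviving copy.

Choose one surviving copy of each vertex of $S$. Copies of adjacent vertices have levels differing by at most $r$, so every arc of $D[S]$ lifts to an arc of $\widehat D[\widehat S]$. Thus $S$ is acyclic. Assigning the variables of all copies $(v,\omega)$ to $v$ gives property 2.

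The independent variables $\xi_y$ of Section 4.2 show that distinct vertices $y,y'$ both lie in $\widehat S$ with probability at most $4\Lambda^2u_yu_{y'}$. Requiring survival therefore causes a further loss in (17) of at most
$$4\Lambda^2p^2\sum_v\sum_{v'\in N(v)}\ \sum_{i'>i+r}2^iz_{v,i}z_{v',i'}\le4\Lambda^2\,2^{-r-1}p\Delta U\le0.1U.$$
Write $\pi_v(\ell)=\mathbb P(v\in S)$. By (16), we conclude that $3\sum_va_v\pi_v(\ell)\ge0.6U$. That is,
$$\sum_va_v\pi_v(\ell)\ge\frac p5\sum_va_v\qquad\text{for every }\ell\in[0,M]^V.\tag{18}$$

**Choosing the levels.** The set $S$ is a fixed measurable function of the initial particles, the proposals and their attached variables. The joint law of these inputs is continuous in $\ell$ in total variation. Hence each $\pi_v$ is continuous.

By Brouwer's theorem, the map
$$\ell_v\longmapsto\min\big\{M,\max\{0,\ \ell_v+p/10-\pi_v(\ell)\}\big\}$$
has a fixed point in $[0,M]^V$. At this point, $\ell_v>0$ implies $\pi_v\le p/10$, and $\ell_v<M$ implies $\pi_v\ge p/10$. Since $a_v=1$ when $\ell_v=0$, inequality (18) gives
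$$\frac p{10}\sum_va_v\le\sum_va_v\Big(\pi_v-\frac p{10}\Big)\le n.$$
Thus every $a_v$ is less than $2^M$, and so every $\ell_v$ is less than $M$. It follows that $\pi_v\ge p/10$ for all $v$. This is property 1. ∎

## 6. Proof of Theorem 2

We use the following form of the Chernoff bound. A sum of independent $[0,b]$-valued variables with mean at most $\nu$ exceeds $2\nu$ with probability at most $e^{-\nu/(3b)}$. We also use the symmetric Lovász local lemma. Events of probability at most $\rho$, each mutually independent of all but at most $h$ others, can all be avoided if $e\rho(h+1)\le1$.

We may assume that $\Delta$ is large. Set $s=\Delta^{1/2}$ for part (a), and $s=\Delta^{\varepsilon/2}$ for part (b). Suppose that the uncoloured vertices induce a graph of maximum degree at most $d$, where $\Delta/\log\Delta\le d\le\Delta$. We show how to halve this bound.

First partition the uncoloured vertices into $\lceil d/s\rceil$ parts, so that each of them has at most $2s$ neighbours in each part. Such a partition exists by the local lemma. Indeed, in a uniformly random partition, each requirement fails with probability at most $e^{-s/3}$ and shares variables with at most $\Delta^3$ others.

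Each part induces maximum degree at most $2s$. It therefore has a random acyclic set containing each of its vertices with probability at least $q$, where
$$
q=\begin{cases}
\Omega\big(\log s/(s\log\log s)\big)&\text{in part (a), by Proposition 10},\\[2pt]
\Omega(\log s/s)&\text{in part (b), by Theorem 1(b)}.
\end{cases}
$$
Take $\lceil2/q\rceil$ samples in each part, all independent, and give each sample a new colour. This uses $O(d/(sq))$ colours. Each vertex remains uncovered with probability at most $e^{-2}<1/4$.

The number of uncovered neighbours of a given vertex is a sum of independent contributions from the parts. Each contribution is at most $2s$, and the sum has mean at most $d/4$. So the sum exceeds $d/2$ with probability at most
$$\exp\Big(-\frac d{24s}\Big)\le\exp\Big(-\frac{\Delta}{24s\log\Delta}\Big).\tag{19}$$

In part (b), this is less than $1/n$, so a union bound avoids all these events.

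In part (a), each event depends only on variables within distance $\sqrt{2s}+1$ of its vertex. It therefore shares variables with at most
$$\Delta^{2\sqrt{2s}+3}=\exp\big(O(\Delta^{1/4}\log\Delta)\big)$$
other events. The bound (19) is $\exp(-\sqrt\Delta/(24\log\Delta))$, so the local lemma avoids them all.

In both cases, $O(d/(sq))$ colours reduce the maximum degree of the uncoloured graph to at most $d/2$. Repeat with $d=\Delta,\Delta/2,\dots$ until the degree bound is below $\Delta/\log\Delta$. Then colour the remaining underlying graph greedily. The total number of colours is
$$O\Big(\frac{\Delta}{sq}+\frac{\Delta}{\log\Delta}\Big).$$
This is $O(\Delta\log\log\Delta/\log\Delta)$ in part (a), and $O_\varepsilon(\Delta/\log\Delta)$ in part (b). ∎
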